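\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathop{\mathrm{tr}}}
\newcommand{\len}{\mathop{\mathrm{len}}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mr}[1]{\mathcal{#1}}
\newcommand{\bc}{\bar\chi}

\begin{document}
\title{Representation growth and random expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a finite group $G$ has at most $(2n)^K$ irreducible representations of dimension at most $n$, for every $n$. We prove that $(K+\log\log|G|)^C$ random elements of $G$ give an expander with high probability, where $C$ is an absolute constant. Nothing is assumed about the structure or the rank of $G$. For bounded $K$ this is exponentially smaller than the Alon--Roichman bound.

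As an application, $(\log\log|G|)^C$ random elements suffice in every finite group without abelian composition factors, which is optimal up to the value of $C$.
\end{abstract}

{
\renewcommand{\thetheorem}{\arabic{theorem}}
\section*{Introduction}

Lubotzky and Weiss~\cite{LW} asked whether expansion is a property of a family of finite groups, rather than of the chosen generators. It is not~\cite{ALW}. Kassabov~\cite{K} showed this for the groups $\SL_{3l}(\F_p)$: the standard generators do not expand, but the generators coming from a non-commutative universal lattice do. His construction led to expanding generators for all non-abelian finite simple groups~\cite{KLN,BGT}.

Two questions remain. Which finite groups have small expanding sets? Are such sets exceptional or typical? This paper gives one sufficient condition which addresses both. It depends only on the character degrees of the group.

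\begin{definition}
For a tuple $x=(x_1,\dots,x_k)$ in a finite group $G$ put
$$
B_x=\frac1k\sum_{i=1}^k x_i\in\C[G].
$$
The tuple is \emph{$\lambda$-expanding} if $\|\pi(B_x)\|\le\lambda$ for every nontrivial irreducible unitary representation $\pi$ of $G$.
\end{definition}

In this case all nontrivial normalized eigenvalues of the Cayley graph lie in $[-\lambda,\lambda]$, and the Kazhdan constant is at least $\sqrt{2-2\lambda}$.

Alon and Roichman~\cite{AR} proved that $O(\log|G|)$ random elements are $\frac12$-expanding in any finite group. The proofs in~\cite{LR,LoS} replace $|G|$ by the sum of the character degrees. This sum is at least $|G|^{1/2}$, so the bound stays logarithmic for every group. Generation is much cheaper: by Lubotzky~\cite{Lu}, a $d$-generated group is generated by $O(d+\log\log|G|)$ random elements. Our main result brings expansion close to this scale. Let $r_n(G)$ be the number of irreducible representations of $G$ of dimension at most $n$.

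\begin{theorem}
\label{main}
There is an absolute constant $C$ with the following property. Let $G$ be a finite group and let $L\ge2$ satisfy
\begin{equation}
\label{hyp}
\log|G|\le e^L \qquad\mbox{and}\qquad r_n(G)\le(2n)^L\quad\mbox{for all }n\ge1 .
\end{equation}
If $k\ge L^C$, then $k$ independent uniform elements of $G$ form a $\frac1L$-expanding tuple with probability at least $1-e^{-L}$.
\end{theorem}

The group $(\Z/2)^L$ shows that a power of $L$ is needed. The proof uses the classification of finite simple groups.

\subsection*{Groups without abelian composition factors.}

Sabatini~\cite[Question 4.4]{Sa} asks whether $d$-generated groups without abelian composition factors have expanding sets of bounded size. Besides the simple groups, this is known for certain iterated wreath products~\cite{RSW} and for powers of simple groups of Lie type~\cite{LSh}. Random pairs are known to expand in simple groups of bounded rank~\cite{BG,BGGT}. The next theorem covers the whole class, with arbitrary ranks, multiplicities and extensions, at the price of a very slowly growing number of generators.

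\begin{theorem}
\label{anab}
Let $|G|\ge 16$, and let $a(G)$ be the product of the orders of the abelian composition factors of $G$. If
$$
k\ge\left(2+\log a(G)+\log\log|G|\right)^C,
$$
then $k$ random elements of $G$ are $\frac12$-expanding with probability at least $1-1/\log|G|$. In particular, a power of $\log\log|G|$ suffices when $G$ has no abelian composition factors. This is optimal up to the exponent, even for $2$-generated groups.
\end{theorem}

\subsection*{Polynomial representation growth.}

\begin{corollary}
\label{prg}
Let $\Gamma$ be a discrete or profinite group such that $r_n(\Gamma)$ is bounded by a polynomial in $n$. Then $(\log\log|G|)^C$ random elements of a finite (continuous) quotient $G$ of $\Gamma$ are $\frac12$-expanding, with probability tending to $1$ as $|G|\to\infty$.
\end{corollary}

By~\cite{LM} this applies to arithmetic groups of characteristic zero with the congruence subgroup property. For example, it applies to $\SL_d(\Z/m)$ for fixed $d\ge3$ and all moduli $m$.

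\medskip

These results fall short of bounded degree, so Sabatini's question stays open. Nor does Theorem~\ref{main} characterize the expanding families, since these can have exponential representation growth~\cite[Section 2]{Sa}. We do not address the conjecture, discussed in~\cite{K}, that universal lattices are boundedly generated.

\medskip

The proof has two ingredients. The first is Schur orthogonality: two random translates of a subspace of relative dimension $\delta$ overlap in proportion $\delta^2$. Hence a few new generators nearly square the proportion of large singular values. We claim no novelty for this elementary step, which is enough for any single representation. It is not enough for a union bound, because it can fail with probability a small power of $\delta$, and $\delta$ is not small at the start.

The second ingredient, which is the main point of the paper, supplies a very small starting value of $\delta$. We show that a large irreducible character ratio is bounded pointwise by an average of simpler character ratios (Theorem~\ref{dom}). The bound loses nothing in the exponent, except in one case which is never iterated, so it can drive a long induction. Passing from character estimates to eigenvalue counts is the usual trace method, as in~\cite{SX,BG}. Representation growth was earlier connected to expansion by Meshulam and Wigderson~\cite{MW}.

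Section~\ref{outline} proves Theorem~\ref{main} assuming Lemma~\ref{step} and Theorem~\ref{dom}. The lemma is proved in Section~\ref{adding}. Section~\ref{simple} collects estimates for simple groups and primitive linear groups, which are used in Section~\ref{domination} to prove Theorem~\ref{dom}. The applications are deduced in Section~\ref{applications}.

\subsection*{Notations}

Logarithms are natural. The letters $c$ and $C$ denote positive absolute constants which may change from line to line. We write $\E$ for a uniform average and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The normalized character of a representation $\pi$ is $\bc_\pi=\chi_\pi/\dim\pi$. A group is \emph{semisimple} if it is a direct product of non-abelian simple groups.

A \emph{mixture} on $G$ is a convex combination $\theta=\sum w_\rho\bc_\rho$ of normalized irreducible characters which takes only non-negative values. Its \emph{constituents} are the $\rho$ with $w_\rho>0$. Its \emph{mean} $\E_g\theta(g)$ is the weight of the trivial character.

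A function $f$ on a subgroup $H\le G$ is always extended by zero, and
$$
f^G(g)=\E_{x\in G}\,f(x^{-1}gx).
$$
If $f$ is a normalized character of $H$, then $f^G$ is the normalized induced character. The average of $f^G$ over $G$ is the average of $f$ over $H$ divided by $|G:H|$.

Replacing $L$ by a bounded power of it, we assume in Sections~\ref{outline}--\ref{domination} that $L$ is an integer which is large compared with the absolute constants occurring there. Note that (\ref{hyp}) passes to the quotients of $G$.
}

\section{Proof of Theorem~\ref{main}}
\label{outline}

For an irreducible $\pi$, let $\nu_\pi(x,\lambda)$ be the proportion of the singular values of $\pi(B_x)$ which exceed $\lambda$. Given numbers $\delta=(\delta_\pi)$ indexed by a set $\mr S$ of irreducible representations, put
$$
p(k,\lambda,\delta)=\mathop{\mathrm{Prob}}_{x\in G^k}\left(\nu_\pi(x,\lambda)>\delta_\pi\mbox{ for some }\pi\in\mr S\right).
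$$

\begin{lemma}
\label{step}
Let $\lambda>0$, $0<\Delta\le1$ and $m=\lceil64\Delta^{-2}\rceil$. Let $M\ge1$ and $k\ge4Mm/\Delta$ be integers. If $0\le\delta_\pi\le\delta_0:=2^{-48}\Delta^{16}$ for all $\pi\in\mr S$, then
$$
p(k,\lambda+\Delta,\delta^{3/2})\le2\,p(k-Mm,\lambda,\delta)+2\sum_{\pi\in\mr S}\delta_\pi^{M/8}.
$$
\end{lemma}

\begin{theorem}
\label{dom}
There is an absolute constant $0<\gamma\le1$ such that every group $G$ satisfying (\ref{hyp}) has a set $\mr F(G)$ of at most $e^{2L}$ nontrivial irreducible representations with the following property. Let $N$ be an abelian or semisimple normal subgroup. Let $\pi$ be irreducible of dimension $D$ with $\log D\ge L^{20}$, and put $\epsilon=D^{-L^{-12}}$. Then there is a mixture $\theta$ of mean at most $\epsilon$ such that one of the following holds.

a) $|\bc_\pi|\le\theta$, and all constituents of $\theta$ are trivial on $N$.

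b) $|\bc_\pi|\le\theta+\epsilon$, and all constituents of $\theta$ have dimension at most $D^{1/2}$.

c) $|\bc_\pi|\le\theta^\gamma+\epsilon$, and all nontrivial constituents of $\theta$ lie in $\mr F(G)$.
\end{theorem}

The induction runs along the following standard series.

\begin{lemma}
\label{series}
A finite group $G$ with $|G|\ge16$ has a normal series $G=N_0\ge N_1\ge\dots\ge N_h=1$ with $h\le C(\log\log|G|)^2$ whose factors are abelian or semisimple.
\end{lemma}
\textbf{Proof:}
A solvable section of $G$ has derived length $O(\log\log|G|)$, see~\cite{Gl}. Divide by the solvable radical, and suppose that the socle of the quotient has $n$ simple factors. The kernel of the action on these factors is solvable modulo the socle, by Schreier's conjecture. The image lies in $\Sym(n)$. It has fewer than $n/2$ non-abelian composition factors, since their orders are divisible by $4$ and $2^n\nmid n!$. So passing to the image divides the number of non-abelian composition factors by at least $3$. This can happen only $O(\log\log|G|)$ times. $\square$

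\bigskip

\noindent
\textbf{Proof of Theorem~\ref{main}:}
Fix a normal series with at most $CL^2$ abelian or semisimple factors, and put
$$
\lambda_1=\frac1{2L},\quad \lambda_0=\lambda_1^{1/\gamma},\quad b=\lceil2/\gamma\rceil+6,
$$
$$
\Delta=L^{-b},\quad A=L^{2b+20},\quad M=L^{3b+30}.
$$
Then $\Delta\le\lambda_0L^{-6}$. Let $m$ and $\delta_0$ be as in Lemma~\ref{step}. All these numbers and their inverses are bounded by fixed powers of $L$. Therefore, if the exponent in $k\ge L^C$ is large, all tuples below have length at least $k/4$ and Lemma~\ref{step} applies to them.

Let $\mr S_0$ consist of the nontrivial irreducible representations with $\log\dim\pi<A$, together with the members of all sets $\mr F(G/N_i)$. By (\ref{hyp}) we have $|\mr S_0|\le e^{L^2A}$.

\medskip
\noindent
\textbf{Claim:} Let $k'\ge k/2$. With probability at least $1-e^{-L^7}$, a random $x\in G^{k'}$ satisfies $\|\pi(B_x)\|\le\lambda_0$ for all $\pi\in\mr S_0$.

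\medskip
\noindent
\textbf{Proof of the Claim:}
Put $k''=k'-3LMm$. For $\pi\in\mr S_0$ and $x\in G^{k''}$ let $f(x)=\|\pi(B_x)\|_2/\sqrt{\dim\pi}$. Then $\E f^2=1/k''$, and changing one coordinate changes $f$ by at most $2/k''$. By the bounded differences inequality, $f>2(k'')^{-1/4}$ has probability at most $e^{-\sqrt{k''}/2}$. Since $\nu_\pi(x,\lambda_0/2)\le4f^2/\lambda_0^2$, we get
$$
p(k'',\lambda_0/2,\delta_0)\le|\mr S_0|\,e^{-\sqrt{k''}/2}.
$$
Apply Lemma~\ref{step} $3L$ times. The threshold stays below $\lambda_0$. The allowed proportion becomes $\delta_0^{(3/2)^{3L}}<1/|G|$, which leaves room for no singular value. The failure probability is at most
$$
2^{3L}|\mr S_0|\left(e^{-\sqrt{k''}/2}+3L\,e^{-M/8}\right)\le e^{-L^7}.\quad\square
$$

Divide the remaining nontrivial irreducible representations into classes. The class $(i,s)$ consists of those which are trivial on $N_{i+1}$, nontrivial on $N_i$, and satisfy $2^s\le\log\dim\pi<2^{s+1}$. There are $R\le L^4$ nonempty classes, and we order them lexicographically. For $0\le j\le R$ put
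$$
k_j=k-(R-j)LMm\ge k/2,\qquad \mu_j=\lambda_1+j(L+1)\Delta\le1/L .
$$
Let $q_j$ be the probability that a random $x\in G^{k_j}$ has $\|\rho(B_x)\|>\mu_j$ for some $\rho$ in the first $j$ classes. Then $q_0=0$, and we will show that
\begin{equation}
\label{rec}
q_{j+1}\le2^L\left(q_j+(L+1)e^{-L^7}\right).
\end{equation}
This gives $q_R\le e^{-L^6}$, which together with the Claim proves the theorem.

Outside an event of probability $q_j+e^{-L^7}$, a tuple $x\in G^{k_j}$ has norm at most $\mu_j$ on the first $j$ classes and at most $\lambda_0$ on $\mr S_0$. Fix such a tuple. Let $\pi$, of dimension $D$, belong to the next class $(i,s)$. Apply Theorem~\ref{dom} to the group $G/N_{i+1}$ and its subgroup $N_i/N_{i+1}$.

Put $n=\lceil L^{-13}\log D\rceil$. The element $(B_x^*B_x)^n$ is a probability measure on $G$; let $w$ be distributed according to it. For any $\rho$, the expectation of $\bc_\rho(w)$ is the normalized trace of $\rho(B_x^*B_x)^n$, which is at most $\|\rho(B_x)\|^{2n}$.

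In cases a) and b) every nontrivial constituent of $\theta$ lies in $\mr S_0$ or in an earlier class. So the expectation of $\theta(w)$ is at most $\mu_j^{2n}+\epsilon$. In case c), Jensen's inequality bounds the expectation of $\theta(w)^\gamma$ by $(\lambda_0^{2n}+\epsilon)^\gamma\le\mu_j^{2n}+\epsilon^\gamma$. By the choice of $n$ we have $\epsilon^\gamma\le\lambda_1^{2n}$. Thus in all cases
$$
\frac1D\tr\pi(B_x^*B_x)^n\le3\mu_j^{2n}.
$$
It follows that
$$
\nu_\pi(x,\mu_j+\Delta)\le3(1+\Delta)^{-2n}\le D^{-L^{-b-14}}=:\delta_\pi ,
$$
and $\delta_\pi\le\delta_0$ because $\log D\ge A$.

Set $\delta_\rho=0$ on the first $j$ classes. For the union of the first $j+1$ classes we have shown that $p(k_j,\mu_j+\Delta,\delta)\le q_j+e^{-L^7}$. By (\ref{hyp}),
$$
\sum_\pi\delta_\pi^{M/8}\le\left(2e^{2^{s+1}}\right)^L e^{-2^sL^{2b+15}}\le e^{-2^s}\le e^{-L^7}.
$$
Now apply Lemma~\ref{step} $L$ times. The length becomes $k_{j+1}$ and the threshold becomes $\mu_{j+1}$. Since $(3/2)^L>L^{b+14}$, each $\delta_\pi$ drops below $1/\dim\pi$. This proves (\ref{rec}). $\square$

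\section{Adding random generators}
\label{adding}

\textbf{Proof of Lemma~\ref{step}:}
Choose $y\in G^k$ uniformly. Permute its coordinates at random, and cut the result into a tuple $x$ of length $k-Mm$ and $M$ batches of length $m$. The tuple $x$ and the batches are independent and uniform.

Let $\pi\in\mr S$ have dimension $D$; we omit $\pi$ when writing operators. Let $P$ be the projection onto the span of the left singular vectors of $B_x$ with singular value above $\lambda$, so that $\|(1-P)B_x\|\le\lambda$. For a batch $z$ write
$$
PB_zB_z^*P=\frac1mP+E_z,\qquad E_z=\frac1{m^2}\sum_{i\ne j}Pz_iz_j^{-1}P .
$$
Call $z$ \emph{heavy for $\pi$} if $2^{10}\Delta^{-4}\|E_z\|_2^2>\delta_\pi^{3/2}D$. Let $\mr E$ be the event that for some $\pi\in\mr S$ at least half of the batches are heavy.

By Schur's lemma, $\E_g\|PgP\|_2^2=(\tr P)^2/D$. If $\nu_\pi(x,\lambda)\le\delta_\pi$, then convexity bounds the expectation of $\|E_z\|_2^2$, given $x$, by $\delta_\pi^2D$. So the batches are heavy independently, each with probability at most $2^{10}\Delta^{-4}\delta_\pi^{1/2}\le\delta_\pi^{1/4}/4$. (If $\delta_\pi=0$, then $P=0$ and no batch is heavy.) Hence
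$$
\mathrm{Prob}(\mr E)\le p(k-Mm,\lambda,\delta)+\sum_\pi\delta_\pi^{M/8}.
$$

It remains to show that $\mr E$ has conditional probability at least $1/2$ for every $y$ such that $\nu_\pi(y,\lambda+\Delta)>\delta_\pi^{3/2}$ for some $\pi$. Fix such $y$ and $\pi$. Let $Q$ be the projection onto the span of the right singular vectors of $B_y$ with singular value above $\lambda+\Delta$. Its rank $q$ exceeds $\delta_\pi^{3/2}D$.

We have $\|B_x-B_y\|\le2Mm/k\le\Delta/2$. So a unit vector $v$ in the range of $Q$ satisfies
$$
\|PB_yv\|\ge\|B_yv\|-\|(1-P)B_yv\|\ge\Delta/2,
$$
and therefore $\|PB_yQ\|_2\ge\Delta\sqrt q/2$.

A batch is a sample without replacement from $y$, and $\|y_iQ\|_2^2=q$. Hence the expectation of $\|(B_z-B_y)Q\|_2^2$ is at most $q/m$. Two applications of Markov's inequality show that, with probability at least $1/2$, at least half of the batches satisfy
$$
\|(B_z-B_y)Q\|_2\le2\sqrt{q/m}\le\Delta\sqrt q/4 .
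$$
For such a batch, $\tr(QB_z^*PB_z)=\|PB_zQ\|_2^2\ge\Delta^2q/16$. On the other hand, this trace is at most the sum of the $q$ largest eigenvalues of $B_z^*PB_z$, which has the same spectrum as $P/m+E_z$. Thus
$$
\Delta^2q/16\le q/m+\sqrt q\,\|E_z\|_2 .
$$
This gives $q\le2^{10}\Delta^{-4}\|E_z\|_2^2$, so the batch is heavy. $\square$

\section{Simple groups and primitive linear groups}
\label{simple}

In this section $S$ is a non-abelian simple group whose order exceeds a large absolute constant. We attach to it a set $\Omega=\Omega_S$ and a number $\kappa$.

If $S=\Alt(r)$, then $\Omega$ is the set of $r$ points and $\kappa=1/\log r$. If $S$ is of Lie type, then $\kappa=1$. In rank at most $8$ we let $\Omega$ be the set of Borel subgroups. Otherwise $S$ is classical, with natural module $F^r$. Then $\Omega$ is the set of singular $1$-spaces or, for $\PSL_r$, the set of incident point--hyperplane pairs.

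In all cases $\Aut(S)$ acts on $\Omega$, and $S$ is transitive with at most $C$ orbits on $\Omega^2$. For $g\in\Aut(S)$, let $\fix(g)$ be the proportion of points of $\Omega$ fixed by $g$, and let
$$
\len(g)=\frac{\log|g^S|}{\log|S|}.
$$

We use the following published results.
\begin{enumerate}
\item[(S1)] If $\chi$ is an irreducible character of $S$ and $y\in S$, then $|\chi(y)|\le\chi(1)^{1-c\kappa\len(y)}$. For Lie type this is~\cite[Theorem A]{LT}. For $\Alt(r)$ it follows from~\cite[Theorem B]{MS}, which gives the exponent $1-c\min\{1,\log(r/f)/\log r\}$ for a permutation in $\Sym(r)$ with $f$ fixed points.\footnote{The characters which split in $\Alt(r)$ have degree at least $e^{cr}$, and their exceptional values are at most $e^{C\sqrt r\log r}$.}
\item[(S2)] $\sum_\chi\chi(1)^{-2}\le C$, see~\cite[Theorem 1.1]{LS2}.
\item[(S3)] For $1\ne y\in S$, every element of $S$ is a product of at most $C/\len(y)$ conjugates of $y$, see~\cite[Theorem 1.1]{LS1}.
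\item[(S4)] A nontrivial complex projective representation of $S$ has dimension at least $|\Omega|^c$; for Lie type see~\cite{LaS}. Hence $S$ is a section of $\Sym(n)$ only if $n\ge|\Omega|^c$, because such a section has a proper subgroup of index at most $n$.
\end{enumerate}
We also use that every non-abelian simple group is $2$-generated, so that $|\Aut(S)|\le|S|^2$, and that all its elements are commutators~\cite{LOST}. The next estimates are standard, and we include the argument.

\begin{lemma}
\label{support}
a) For $X\ge1$, at most $X^C$ elements $y\in S$ have $|y^S|\le X$.

b) If $g\in\Aut(S)$ and $\len(g)\le c$, then $\fix(g)\ge|\Omega|^{-C\len(g)}$.

c) If $t\ge1$ and $|\Omega|^t\le|S|^c$, then $S$ has at most $|\Omega|^{(1-c\kappa)t}$ orbits on $\Omega^t$.
\end{lemma}
\textbf{Proof:}
In bounded rank, $|\Omega|$ and all nontrivial classes have size at least a fixed power of $|S|$, so there is nothing to prove.

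Let $S$ be classical, so that $\log|S|\asymp r^2\log|F|$ and $\log|\Omega|\asymp r\log|F|$. Let $g\ne1$ be induced by a semilinear map. Choose $u\le r/10$ maximal such that there are linearly independent vectors $v_1,gv_1,\dots,v_u,gv_u$. By Witt's lemma, the pointwise stabilizer of the $v_i$ moves the tuple of lines $Fgv_i$ to at least $|F|^{ur/2}$ positions. Hence $u\le Cr\len(g)$. The same count with hyperplanes shows that $\len(g)$ is bounded below when $g$ involves the duality of $\PSL_r$.

If $\len(g)$ is small, then $u+1\le r/10$. By maximality, $gv\in U+Fv$ for all $v\notin U$, where $U$ is the span of the $2u$ vectors. This forces $g$ to be linear and to act on a complement of $U$ as a scalar modulo $U$. So $g$ has an eigenspace of codimension $s$, where $1\le s\le4u\le Cr\len(g)$. There are at most $|F|^{Crs}$ maps with an eigenspace of codimension at most $s$, and each fixes a proportion at least $|F|^{-Cs}$ of $\Omega$. This gives a) and b).

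In c) the ratio $t/r$ is small. An orbit is determined by the linear relations and the pairings among the entries of a tuple. So there are at most $|F|^{Ct^2}\le|\Omega|^{t/2}$ orbits.

For $\Alt(r)$, the same argument with distinct points shows that $g$ moves at most $Cr\len(g)$ points, which gives a) and b). In c) we have $t\le r/2$, and there are at most $t^t\le2^{-t}r^t$ orbits. $\square$

\begin{lemma}
\label{proj}
Let $S$ be normal in a group $H$. Suppose that $H$ acts by $*$-automorphisms on a matrix algebra $\End(U)$ of dimension $b>1$, and that $S$ fixes only the scalars. Then the normalized character $\phi$ of this action satisfies
$$
\phi(g)^{1/2}\le b^{-c\kappa\len(g)}+Cb^{-1/8},
$$
where $\len$ refers to the automorphism of $S$ induced by $g$. Moreover $|\Omega|^c\le b\le|S|$.
\end{lemma}
\textbf{Proof:}
The space $U$ is an irreducible projective representation of $S$ of dimension $d=\sqrt b$, which gives the last statement. An irreducible representation $\rho$ of $S$ occurs in $\End(U)$ at most $\dim\rho$ times. By (S2), the constituents of dimension at most $d^{1/4}$ therefore span a subspace of dimension at most $Cd$. Now (S1) gives
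$$
\phi(y)\le d^{-c\kappa\len(y)}+C/d\qquad\mbox{for }y\in S .
$$

Any $g\in H$ acts as conjugation by a unitary $\hat g$, and $\phi(g)=|\tr\hat g|^2/d^2$. By Schur's lemma,
$$
\phi(g)=\frac1d\,\E_{x\in S}\tr\left(\hat g^{-1}\hat x^{-1}\hat g\hat x\right)\le\left(\E_{x\in S}\,\phi([g,x])\right)^{1/2}.
$$
We may assume that $g$ acts nontrivially on $S$. The commutator $[g,x]$ is uniformly distributed on $|g^S|$ elements. By Lemma~\ref{support}a), we have $\len([g,x])\ge c\len(g)$ outside an event of probability $p\le|g^S|^{-1/2}$.

Put $u=d^{-c\kappa\len(g)}$ with $c$ small. Then $p\le\min\{u,1/2\}$, and this implies $p+(1-p)u\le u^{1/4}$. Hence $\phi(g)^2\le u^{1/4}+C/d$, as required. $\square$

\begin{lemma}
\label{prim}
Let $T\le\GL(V)$ be irreducible and primitive, where $V=\F_p^m$. Then $T$ has a cyclic normal subgroup $Z$ and an invariant family of at most $\log_2m$ subnormal quasisimple subgroups $\tilde S_i$, with simple quotients $S_i$, such that
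$$
|T:Z|\le e^{C\log^2(2m)}\prod_i|S_i|^2 .
$$
Let $\tilde S$ be one of them, with $|S|$ large, and let $g\in T$. Then the proportion of vectors fixed by $g$ is at most $|V|^{-c\len(g)}$ if $g$ normalizes $\tilde S$, and at most $|V|^{-c}$ otherwise.
\end{lemma}
\textbf{Proof:}
Every normal subgroup of $T$ acts homogeneously on $V$. Let $Z$ be a maximal abelian normal subgroup. It spans a field, so it is cyclic and its centralizer $T_0$ has index at most $m$.

All abelian characteristic subgroups of $T_0$ lie in $Z$. Hence the Fitting subgroup $Y$ of $T_0$ has class at most $2$ and center $Z$. Its order is prime to $p$, and its absolutely irreducible constituents are faithful, so $|Y:Z|\le m^2$.

Let $\tilde S_i$ be the components of $T_0$. An absolutely irreducible constituent of their product is a faithful tensor product. So there are at most $\log_2m$ components, and none of them fixes a nonzero vector.

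The group $T_0/Z$ acts faithfully on the generalized Fitting subgroup $Y\prod\tilde S_i$. At most $|Y:Z|^{1+\log_2|Y:Z|}$ automorphisms of $Y$ are trivial on $Z$. This gives the bound on $|T:Z|$.

If $\tilde S$ lies in a group generated by $u$ conjugates of $g$, then the fixed space of $g$ has codimension at least $m/u$. Suppose that $g$ normalizes $\tilde S$ and acts nontrivially on $S$. By Lemma~\ref{support}a), some commutator $[g,x]$ has length at least $c\len(g)$. Applying (S3) to two generators of $S$, we may take $u\le C/\len(g)$. If $g$ does not normalize $\tilde S$, then $[[g,x],y]=[x,y]$ for all $x,y\in\tilde S$. Two commutators generate $\tilde S$, so we may take $u=8$. $\square$

\section{Domination of characters}
\label{domination}

\textbf{Proof of Theorem~\ref{dom}:}
Fix a chief series of $G$. Each chief factor $S_1\times\dots\times S_u$, with $S_i$ as in Section~\ref{simple}, gives a transitive action of $G$ on $\bigsqcup_i\Omega_{S_i}$. This action has at most $C+u$ orbits on pairs, and hence at most $C+u$ irreducible constituents. Let $\mr F(G)$ be the set of nontrivial constituents of all these actions. Then $|\mr F(G)|\le C\log|G|\le e^{2L}$.

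We will use that a subgroup $H$ of index at most $n$ satisfies
\begin{equation}
\label{sub}
r_m(H)\le n\,r_{nm}(G)\le(2nm)^{2L},
\end{equation}
by Frobenius reciprocity. Put $\ell=\log D$, so that $L^{20}\le\ell\le e^L$.

\medskip
\noindent
\textbf{Step 1: Clifford theory.}
Replace $\pi$ by its Clifford correspondent with respect to $N$. Then keep passing to Clifford correspondents, as long as some normal subgroup $W$ of the current group acts inhomogeneously.

The subgroup $N$ lies in all the inertia groups which arise. Indeed, if $N$ is abelian, then it acts by scalars after the first step. If $N$ is semisimple, then $N=(N\cap W)\times N'$, where $N'$ centralizes $W$.

We obtain $\pi=\mathrm{Ind}_H^G\tau$, where $N\le H$ and $\tau$ is homogeneous on every normal subgroup of $H$. Put $n=|G:H|$. We have
$$
|\bc_\pi|\le|\bc_\tau|^G .
$$
If $\log n\ge\ell/L^{11}$, then a) holds with $\theta$ the normalized permutation character on $G/H$. From now on we assume that $\log n<\ell/L^{11}$.

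\medskip
\noindent
\textbf{Step 2: Blocks.}
Let $1=W_0<W_1<\dots<W_s=H$ be a chief series of $H$. By homogeneity, $\tau(W_i)$ spans a full matrix algebra $\mr A_i$. Let $\mr C_i$ be the commutant of $\mr A_{i-1}$ in $\mr A_i$. Then $\End(\tau)=\bigotimes_i\mr C_i$, and $H$ acts on each matrix algebra $\mr C_i$ by conjugation. The subgroup $W_{i-1}$ acts trivially on $\mr C_i$, while $X=W_i/W_{i-1}$ fixes only the scalars. We cut each $\mr C_i\ne\C$ into subalgebras $\mr B_j$, called \emph{blocks}, which are permuted by $H$.

Suppose first that $X=\prod S_j$ is non-abelian. An irreducible projective representation of $X$ is a tensor product. So $\mr C_i=\bigotimes_j\mr B_j$, where $\mr B_j$ is a matrix algebra in which $S_j$ fixes only the scalars.

Suppose next that $X$ is abelian. Its eigenspaces in $\mr C_i$ are lines spanned by unitaries. The characters which occur form an $H$-invariant subgroup of $\widehat X$, so all characters occur. Write the irreducible $\F_pH$-module $\widehat X$ as a direct sum of subspaces $V_j$ permuted by $H$, with the $V_j$ as small as possible. The stabilizer of $V_j$ is then irreducible and primitive on it. Let $\mr B_j$ be the sum of the eigenlines indexed by $V_j$.

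In the abelian case, an element $g\in H$ acts on the eigenlines indexed by its fixed vectors through a character of the group of fixed vectors. So its normalized trace on $\mr C_i$, or on a block which it preserves, is the proportion of fixed vectors if this character is trivial there, and is zero otherwise.

Now list the blocks of all the $\mr C_i$ together. Let $b_j=\dim\mr B_j\ge2$, and let $H_j$ be the stabilizer of $\mr B_j$. Let $\phi_j$ be the normalized character of $H_j$ on $\mr B_j$. It takes values in $[0,1]$, and
$$
\ell\le\sum_j\log b_j=2\log\dim\tau\le2\ell .
$$
A cycle of $a\ge2$ blocks contributes a factor at most $b_j^{1-a}\le b_j^{-a/2}$ to the normalized trace of $g$ on $\End(\tau)$. This trace is $|\bc_\tau(g)|^2$, so
\begin{equation}
\label{blocks}
|\bc_\tau(g)|\le\prod_{j:\,g\in H_j}\phi_j(g)^{1/2}\prod_{j:\,g\notin H_j}b_j^{-1/4}\qquad\mbox{for }g\in H .
\end{equation}

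For a set $I$ of blocks let $H_I=\bigcap_{j\in I}H_j$. Multiplication in a fixed order embeds $\bigotimes_{j\in I}\mr B_j$ into $\End(\tau)$ as a representation of $H_I$. The space of $H_I$-invariants in $\End(\tau)$ has dimension at most $|H:H_I|$. Hence
\begin{equation}
\label{mean}
\E_{g\in H}\prod_{j\in I}\phi_j(g)\le\prod_{j\in I}b_j^{-1}.
\end{equation}

The numbers $\log b_j$ lie in at most $2L$ dyadic intervals. So there is $w\ge\log2$ such that the $H$-invariant set $J=\{j: w\le\log b_j<2w\}$ has size $B$ with
$$
\ell/L^2\le Bw\le2\ell .
$$

\medskip
\noindent
\textbf{Step 3: Many blocks.}
Suppose that $B\ge L^2$, and let $t=\lfloor B/L^2\rfloor$. Define
$$
\psi=\E_I\prod_{j\in I}\phi_j ,
$$
where $I$ runs over the $t$-element subsets of $J$. We claim that $|\bc_\tau|\le\psi+e^{-Bw/16}$.

Let $g$ move exactly $a$ blocks of $J$. If $a\ge B/4$, the claim follows from (\ref{blocks}). Otherwise $I$ avoids the moved blocks with probability at least
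$$
(1-2a/B)^t\ge e^{-4at/B}\ge e^{-aw/4}.
$$
Given this event, each of the other blocks of $J$ lies in $I$ with probability $t/(B-a)\le1/2$. By the inequality between arithmetic and geometric means and by (\ref{blocks}),
$$
\psi(g)\ge e^{-aw/4}\prod_{j\in J,\ g\in H_j}\phi_j(g)^{1/2}\ge|\bc_\tau(g)| .
$$

The mixture $\theta=\psi^G$ has mean at most $e^{-tw}\le e^{-\ell/(2L^4)}$, by (\ref{mean}). Its constituents have dimension at most $n(Be^{2w})^t$. Since $\log B+2w\le4Lw$, this is at most $ne^{8\ell/L}\le D^{1/2}$. So b) holds.

\medskip
\noindent
\textbf{Step 4: A large block.}
Suppose that $B<L^2$. Fix $j\in J$ and put $\Lambda=\log b_j$. Then $|H:H_j|<L^2$ and $\ell/L^4\le\Lambda\le2\ell$.

\medskip
\noindent
\textbf{Claim:} There are a simple group $S$, a subgroup $H_*\le H$ with $|G:H_*|\le2nL^3$, and a homomorphism $H_*\to\Aut(S)$ whose image contains $S$, such that
$$
\log|S|\ge\Lambda/L^4,\qquad\Lambda\ge c\log|\Omega_S|,\qquad|\bc_\tau|\le f+Ce^{-c\Lambda}.
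$$
Here $f(g)=e^{-c\kappa\Lambda\len(g)}$ for $g\in H_*$, and $f=0$ elsewhere.

\medskip
\noindent
\textbf{Proof of the Claim:}
By (\ref{blocks}) we have $|\bc_\tau|\le\phi_j^{1/2}+e^{-\Lambda/4}$. If $\mr B_j$ belongs to a simple factor $S$, take $H_*=H_j$ and apply Lemma~\ref{proj}.

Otherwise $\mr B_j$ belongs to a subspace $V=V_j$ with $|V|=e^\Lambda$. Let $T$ be the image of $H_j$ in $\GL(V)$, and let $Z$ be as in Lemma~\ref{prim}. We show that $T$ has a large component.

At least $|V|/|T|$ orbits of $H$ on $\widehat X$ meet $V$, and each has size at most $L^2|T|$. The eigenlines indexed by an orbit span an irreducible representation of $H$, and different orbits give inequivalent representations. So (\ref{sub}) yields
$$
|V|\le(2nL^2|T|)^{3L}.
$$
The preimage of $Z$ in $H_j$ has at least $|Z|$ linear characters, and its index in $G$ is at most $n'=nL^2|T:Z|$. So (\ref{sub}) also yields $|Z|\le(2n')^{2L}$. Together these give $\Lambda\le9L^2\log(2n')$.

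The terms $\log(2nL^2)$ and $\log^2(2\dim V)\le CL^2$ are negligible compared with $\Lambda/L^2$. By Lemma~\ref{prim}, one of the at most $2L$ components, say $\tilde S$, has $\log|S|\ge\Lambda/L^4$.

Let $H_*$ be the normalizer of $\tilde S$ in $H_j$. Since $\phi_j(g)$ is at most the proportion of vectors of $V$ fixed by $g$, Lemma~\ref{prim} gives the bound on $|\bc_\tau|$. Finally, $S$ is a section of $\Sym(V)$, so $\Lambda\ge c\log|\Omega_S|$ by (S4). $\square$

\medskip

Note that $\kappa\ge1/L$. Put
$$
t=\left\lfloor\frac{\Lambda}{L^5\log|\Omega|}\right\rfloor .
$$

Suppose first that $t\ge1$. Then $t\log|\Omega|$ lies between $\Lambda/(2L^5)$ and $\Lambda/L^5$. By Lemma~\ref{support}b), we have $f(g)\le\fix(g)^t$ when $\len(g)\le c$. For the remaining $g$ we have $f(g)\le e^{-c\kappa\Lambda}$.

Regard $\fix^t$ as a normalized permutation character of $H_*$, and let $\theta=(\fix^t)^G$. Then $|\bc_\pi|\le\theta+\epsilon$. Since $|\Omega|^t\le|S|^{1/L}$, Lemma~\ref{support}c) bounds the mean of $\theta$ by $|\Omega|^{-c\kappa t}\le e^{-c\ell/L^{10}}\le\epsilon$. The constituents have dimension at most $2nL^3|\Omega|^t\le D^{1/2}$. So b) holds.

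Suppose finally that $t=0$. Then $\log|\Omega|>\ell/L^9>L$, so $S$ is not alternating and $\kappa=1$. Also $|G:H_*|\le2nL^3<|\Omega|^c$. By (S4), the normal core $Y$ of $H_*$ in $G$ has nontrivial image in $\Aut(S)$.

Intersect $Y$ with the fixed chief series of $G$, and take the smallest term with nontrivial image. This image is normal in the image of $H_*$, so it contains $S$. It is also a quotient of a chief factor of the series. Hence this chief factor is semisimple, exactly one of its simple factors $S_1$ maps onto $S$, and $H_*\to\Aut(S)$ is the conjugation action on $S_1$.

In particular, the function $\fix$ extends from $H_*$ to the full stabilizer of $S_1$ in $G$. For this extension, $\theta=\fix^G$ is the normalized permutation character on $\bigsqcup_i\Omega_{S_i}$. Its mean is at most $1/|\Omega|\le\epsilon$, and its nontrivial constituents lie in $\mr F(G)$.

Since $\Lambda\ge c\log|\Omega|$ and $\kappa=1$, Lemma~\ref{support}b) gives $f\le\fix^\gamma+e^{-c\Lambda}$ for an absolute constant $0<\gamma\le1$. By concavity, $(\fix^\gamma)^G\le\theta^\gamma$. So c) holds, and Theorem~\ref{dom} is proved. $\square$

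\section{Applications}
\label{applications}

\subsection{Groups without abelian composition factors}

\begin{lemma}
\label{growth}
If $|G|\ge16$, then $r_n(G)\le a(G)\,(2n)^{C(\log\log|G|)^3}$ for all $n$.
\end{lemma}
\textbf{Proof:}
Let $X$ be a product of $u\le\log|G|$ non-abelian simple groups. By (S2), for $s\ge2$ we have
$$
\sum_\chi\chi(1)^{-s}\le(1+C2^{-s})^u,
$$
where $\chi$ runs over the irreducible characters of $X$. The right side is at most $2$ for some $s\le C\log\log|G|$. So $r_n(X)\le(2n)^{C\log\log|G|}$.

Now take the series of Lemma~\ref{series}. Let $\pi$ and $\pi_0$ be irreducible representations of $N_i$ of dimension at most $n$ which have a common constituent on $N_{i+1}$. Then $\pi\otimes\bar\pi_0$ contains an irreducible representation $\rho$ of $N_i/N_{i+1}$ of dimension at most $n^2$. Thus $\pi$ is one of the at most $n^3$ constituents of $\pi_0\otimes\rho$. Therefore
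$$
r_n(N_i)\le r_n(N_{i+1})\cdot n^3\cdot r_{n^2}(N_i/N_{i+1}).
$$
For an abelian factor the last term is its order. Multiplying over all $i$ proves the lemma. $\square$

\medskip
\noindent
\textbf{Proof of Theorem~\ref{anab}:}
By Lemma~\ref{growth}, condition (\ref{hyp}) holds with $L=\log_2a(G)+C(\log\log|G|)^3$. So Theorem~\ref{main} applies.

The lower bound is the example of Kantor and Lubotzky~\cite{KL}. For large $r$ the group $G=\Alt(r)^{r!/8}$ is $2$-generated, and $\log\log|G|\sim r\log r$. In each coordinate, $k$ random elements fix a given point with probability $r^{-k}$. Hence they generate $G$ with probability at most $(1-r^{-k})^{r!/8}$, which tends to $0$ if $k\le r/2$. So at least $(\log\log|G|)^{1-o(1)}$ random elements are needed. $\square$

\subsection{Polynomial representation growth}

\noindent
\textbf{Proof of Corollary~\ref{prg}:}
There is $K$ such that $r_n(G)\le r_n(\Gamma)\le(2n)^K$ for all $n$ and all finite quotients $G$. Once $\log\log|G|\ge\max\{K,2\}$, apply Theorem~\ref{main} with $L=\log\log|G|$. $\square$

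\end{document}
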